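\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{lemmaA}[theoremA]{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sect}{\operatorname{Sect}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

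\begin{document}

\title[Closed and Einstein extensions]{The smooth Riemannian extension problem:\\ closed and Einstein extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nondegenerate Poincar\'e--Einstein manifold, whatever its conformal infinity, is a smooth pointed limit of closed Einstein manifolds. The proof closes up an arbitrary asymptotically hyperbolic end with a curvature error which is polynomially small in the volume. As applications, every compact negatively curved manifold with convex boundary is a domain in a closed negatively curved manifold, the strictly convex domains of closed Anosov manifolds are characterized, and Brooks' approximation theorem for Kleinian groups has an Einstein analogue in every dimension $n\geq3$.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $(M,g_M)$ be a Riemannian manifold with boundary. A \emph{Riemannian extension} of $M$ is a Riemannian manifold of the same dimension in whose interior $M$ embeds isometrically. S.~Pigola and G.~Veronelli proved in \cite{PV1} that a complete $M$ always has a complete extension without boundary. They asked what happens when a curvature bound, or the Einstein equation, has to be preserved \cite[Problems 2 and 3]{PV1}. In negative curvature the natural extensions are open: one attaches a funnel to a convex boundary; see \cite{PV2}, and \cite{WZ} for related recent results. We study whether the funnel can be closed up.

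In dimension three there is a classical model for this question. R.~Brooks showed in \cite{Bro}, by means of circle packings, that convex cocompact hyperbolic $3$-manifolds are limits of closed ones. Less is known in higher dimensions. Using the Riemannian hyperbolization of P.~Ontaneda \cite{Ont}, T.~T.~Nguyen Phan \cite{NP} realized every closed nonpositively curved manifold as a totally geodesic hypersurface of another one. Closed extensions with Anosov geodesic flow were constructed by D.~Chen, A.~Erchenko and A.~Gogolev \cite{CEG} for spherical boundaries, and by Y.~Guedes Bonthonneau \cite{GB} in dimension three. The latter paper leaves the higher dimensions open, for lack of a negatively curved manifold to glue to the funnel.

The Einstein case is the most rigid. Complete Einstein metrics with funnel ends come in infinite dimensional families, parametrized by a conformal structure at infinity \cite{GL,Biq,Lee}. Closed Einstein metrics have finite dimensional moduli, and are isolated when the curvature is negative. Closed examples were obtained by gluing by M.~Anderson \cite{And} and R.~Bamler \cite{Bam1}, by J.~Fine and B.~Premoselli \cite{FP}, and by U.~Hamenst\"adt and F.~J\"ackel \cite{HJ2}. In each case an explicit model, conformally flat at infinity, is inserted in a hyperbolic manifold. A general conformal infinity fits in no hyperbolic manifold. Moreover, by analyticity, an exact closed Einstein extension usually does not exist; see Remark \ref{rem-exact}. One is led to the following two problems.

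\begin{problem}[closed extensions]\label{pb-closed}
Let $M$ be compact, with convex boundary and $\sect<\Lambda\leq0$. Does $M$ have a closed extension with $\sect<\Lambda$?
\end{problem}

\begin{problem}[Einstein extensions]\label{pb-einstein}
Let $M$ be a compact domain in a complete Einstein manifold with funnel ends. Does an arbitrarily small perturbation of $M$ have a closed Einstein extension?
\end{problem}

Throughout the paper the dimension is $n\geq3$.

\begin{definition}
A connected manifold $(X,g_X)$ is \emph{asymptotically hyperbolic} if it is the union of a compact domain and a cylinder $[0,\infty)\times Q$, where $(Q,h)$ is closed and possibly disconnected, and the tensor
\[
g_X-(dr^2+e^{2r}h)
\]
is $O(e^{-ar})$ together with each covariant derivative, for some $a\in(0,1]$. It is \emph{Poincar\'e--Einstein} if in addition $\ric=-(n-1)g_X$. It is then \emph{nondegenerate} if the operator
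\[
L=\Delta_L+2(n-1)
\]
on symmetric $2$-tensors has no $L^2$ kernel, $\Delta_L$ being the Lichnerowicz Laplacian.
\end{definition}

This covers the $C^2$ conformally compact Einstein metrics with smooth conformal infinity \cite{CDLS}. Nondegeneracy is the standard hypothesis of their deformation theory, and it holds whenever $\sect\leq0$; see \cite[Theorem A]{Lee}. Our main result solves Problem \ref{pb-einstein} under this hypothesis. We do not treat the degenerate case.

\begin{theoremA}\label{thm-einstein}
Every nondegenerate Poincar\'e--Einstein manifold $(X,g_X)$ is a smooth pointed limit of closed Einstein manifolds. More precisely, let $\Omega\subset X$ be compact, $k\in\mathbb N$ and $\e>0$. There exist a compact domain $M\supset\Omega$, a closed connected $n$-manifold $(N,g_N)$ with $\ric=-(n-1)g_N$, and an embedding $\iota:M\to N$ such that
\[
\|\iota^*g_N-g_X\|_{C^k(M)}<\e .
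\]
Moreover $|\sect+1|<\e$ outside the images of at most four such embeddings.
\end{theoremA}

The geometric part of the proof does not use the Einstein equation. We say that a metric depending on a small parameter $\eta$ is \emph{$O(\eta)$-hyperbolic} on a set if $|\nabla^k(\Rm-\Rm_{-1})|\leq C_k\eta$ there, for every $k\geq0$. Here $\Rm_{-1}$ is the curvature tensor of constant curvature $-1$.

\begin{theoremA}\label{thm-closing}
Let $(X,g_X)$ be asymptotically hyperbolic. There is a constant $C$ such that, for every small $\eta>0$, there exists a closed, possibly disconnected, $n$-manifold $(N_\eta,g_\eta)$ with the following properties.
\begin{enumerate}
\item[(a)] It contains four disjoint isometric copies of $\{r\leq r_\eta\}\subset X$, where $r_\eta\to\infty$ as $\eta\to0$.
\item[(b)] It is $O(\eta)$-hyperbolic outside these copies.
\item[(c)] Its injectivity radius is at least $1/C$, and $\vol N_\eta\leq\eta^{-C}$.
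\end{enumerate}
\end{theoremA}

In particular, Problem \ref{pb-closed} has a positive answer.

\begin{corollaryA}\label{cor-closed}
A compact Riemannian manifold with convex boundary and $\sect<\Lambda\leq0$ has a closed Riemannian extension with $\sect<\Lambda$.
\end{corollaryA}

The decisive point is the polynomial volume bound. Smoothing by slow warping, as in \cite{Ont}, requires collars of width of order $1/\eta$, hence an exponentially large volume. With (c), the error in the Einstein equation is small in $L^p$ for a fixed large $p$, and we show that $L$ is uniformly invertible on this space. By comparison, the perturbation theorem of \cite{HJ1} requires smallness in a weighted $L^2$ norm.

The idea of hyperbolizing a space with cone points and then replacing these points goes back to \cite{Ont,NP}. Our hyperbolization is modelled on the right-angled one of R.~Charney and M.~Davis \cite{CD}, but it preserves arbitrary dihedral angles. We apply it to an almost flat complex of parallelepipeds, obtained by a variant of de Bruijn's multigrid method \cite{dB}. The analysis starts from a heat kernel bound due to Bamler \cite{Bam2}.

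In the last section we prove Corollary \ref{cor-closed}, characterize the strictly convex manifolds having a closed Anosov extension (Corollary \ref{cor-anosov}), and extend Brooks' theorem to all dimensions (Corollary \ref{cor-brooks}).

\section{The closing construction}

This section contains the proof of Theorem \ref{thm-closing}. The letter $C$ denotes constants which may depend on $X$ but not on $\eta$, and $\eta$ is always assumed to be small.

\subsection{Preliminaries on complexes and cones}

Let $K$ be a finite cube complex with embedded cubes, each of which is a face of an $n$-cube. Suppose that its edges are oriented and labelled by a finite set $S$. We require that, in each cube $c$, parallel edges have the same orientation and label, and that different directions have different labels. Write $I(c)\subset S$ for the set of labels of $c$.

\begin{definition}
A \emph{parallelepiped complex} is such a complex $K$ with a symmetric function $G:S\times S\to\R$ for which every matrix $G_{I(c)}$ is positive definite. The cube $c$ is given the metric of the Euclidean parallelepiped whose edge vectors have Gram matrix $G_{I(c)}$.
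\end{definition}

The tangent cone $T_xK$ is the Euclidean cone over a piecewise spherical space $\Sigma_x$, the link of $x$. The \emph{hyperbolic cone} of $x$ is $[0,\infty)\times\Sigma_x$ with the metric $d\rho^2+\sinh^2\!\rho\,g_{\Sigma_x}$.

We call $x$ \emph{almost flat} if there is a homogeneous, piecewise linear, $(1+C\eta)$-bi-Lipschitz homeomorphism $F:T_xK\to\R^n$. In this case $F/|F|$ is a $(1+C\eta)$-bi-Lipschitz map from $\Sigma_x$ to the unit sphere. Hence the hyperbolic cone of $x$ is $(1+C\eta)$-bi-Lipschitz to $\HH^n$.

We shall use twice the Lov\'asz local lemma \cite{AS}. It says that finitely many events can be avoided simultaneously if each is independent of the collection of all but $D\geq1$ of the others, and each has probability at most $1/(4D)$.

\subsection{The proof of Theorem \ref{thm-closing}}

The construction has a Euclidean, an arithmetic and a smoothing part. We state them as three lemmas.

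\begin{lemmaA}\label{lem-complex}
Let $(Q,h)$ be a closed Riemannian $(n-1)$-manifold. There exist $\lambda\in[2,\eta^{-C}]$ and an $n$-dimensional parallelepiped complex $K$ such that:
\begin{enumerate}
\item[(a)] two vertices, the \emph{poles}, have links $(1+C\eta)$-bi-Lipschitz to $(Q,\lambda^2h)$, and all the other points are almost flat;
\item[(b)] $K$ has at most $\eta^{-C}$ cubes, $G$ is integer valued, and the eigenvalues of the matrices $G_{I(c)}$ lie in $[1,\eta^{-C}]$.
\end{enumerate}
\end{lemmaA}

\begin{lemmaA}\label{lem-hyp}
Let $K$ be an $n$-dimensional parallelepiped complex with $G$ integer valued and the eigenvalues of all $G_{I(c)}$ in $[1,\kappa]$. Let $R\geq1$. There is a compact piecewise hyperbolic space $\mathcal H$, with one stratum for each cube of $K$, with the following properties. Call a ball centred in the stratum of $c$ \emph{conical} if it is isometric to the ball of the same radius about the apex in the hyperbolic cone of an interior point of $c$.
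\begin{enumerate}
\item[(a)] Every ball of radius $R$ is contained in a conical ball.
\item[(b)] The stratum of a vertex consists of two points, and the balls of radius $3R$ about them are conical.
\item[(c)] $\vol\mathcal H\leq(\kappa e^R)^{C(n)}\cdot\#\{\text{cubes of }K\}$.
\end{enumerate}
\end{lemmaA}

\begin{lemmaA}\label{lem-smooth}
Let $Y$ be a compact length space and $A\subset Y$ a closed set, both depending on $\eta$. Suppose that the $1$-neighbourhood of $A$ is a smooth Riemannian manifold. Suppose also that each ball $B(y,30)$ with $y\notin A$ is $(1+C\eta)$-bi-Lipschitz to an open subset of $\HH^n$, and is $O(\eta)$-hyperbolic where it meets that neighbourhood. Then $Y$ has a smooth structure and a smooth metric which are unchanged near $A$. The new metric is $(1+C\eta)$-bi-Lipschitz to the old one, and outside $A$ it is $O(\eta)$-hyperbolic with injectivity radius at least $1/C$.
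\end{lemmaA}

\begin{proof}[Proof of Theorem \ref{thm-closing}]
Apply Lemma \ref{lem-complex} to $(Q,h)$, and then Lemma \ref{lem-hyp} with $R=\frac2a\log\frac1\eta$. We get $\vol\mathcal H\leq\eta^{-C}$. The poles give four points of $\mathcal H$, whose $R$-balls are disjoint. Identify each punctured ball with $(0,R)\times Q$ and put $r=\rho+\log(\lambda/2)$. Up to a factor $1+C\eta$, the metric of the ball is
\[
d\rho^2+\lambda^2\sinh^2\!\rho\;h=dr^2+(1-e^{-2\rho})^2e^{2r}h .
\]
For $\rho\geq R/2$, this metric and $g_X$ both differ by $O(\eta)$ from $dr^2+e^{2r}h$. In this region they are $O(\eta)$-hyperbolic, and balls of any fixed radius are $(1+C\eta)$-bi-Lipschitz to open subsets of $\HH^n$.

Let $Y$ be obtained from $\mathcal H$ by replacing each of the four balls $\{\rho\leq3R/4\}$ with the domain of $X$ bounded by the same value of $r$. Let $A$ consist of the four copies of $\{r\leq 2R/3+\log(\lambda/2)\}$. The hypotheses of Lemma \ref{lem-smooth} hold near the gluing hypersurfaces by the above. They hold elsewhere by Lemma \ref{lem-hyp}(a): a conical ball is either centred at one of the four points or modelled on an almost flat point. Lemma \ref{lem-smooth} gives $(N_\eta,g_\eta)$.
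\end{proof}

It remains to prove the three lemmas. For the first one, we cut the upper half-space over $Q$ into tiny cells by many hemispheres, and take the dual cube complex. The main difficulty is to truncate this complex along an almost totally geodesic boundary, so that it can be doubled.

\begin{proof}[Proof of Lemma \ref{lem-complex}]
Put $d=n-1$. Let $Q_\lambda$ be the image of a fixed Nash embedding of $(Q,h)$ under the dilation by $\lambda$. The \emph{chart} at $o\in Q_\lambda$ is the orthogonal projection of $Q_\lambda\cap B(o,1000)$ to $T_oQ_\lambda\cong\R^d$. A chart changes distances by $O(1/\lambda)$, and two charts differ by a Euclidean isometry up to $O(1/\lambda)$.

We call \emph{negligible} an error bounded by $\eta^{-C}/\lambda$, with $C$ independent of $\lambda$. All the other parameters will be powers of $\eta$ chosen independently of $\lambda$. At the end, $\lambda$ is taken to be a sufficiently large power of $1/\eta$.

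\step1 We choose centres in general position. Take a maximal $\eta$-separated subset of $Q_\lambda$. Move each point at random, independently and uniformly, within its $\eta/4$-ball in $Q_\lambda$. The resulting points $p_v$, $v\in\mathcal V$, are the \emph{centres}. In a chart we only use the centres within distance $100$ of the origin. Any $d$ distinct centres define an affine function
\[
\ell(x)=\det(p_1-x,\dots,p_d-x),
\]
whose zero set we call a \emph{fold}. For some power $\theta\leq\eta$ of $\eta$, we can arrange the following in every chart.
\begin{enumerate}
\item[(i)] $|\det(p_1-p_0,\dots,p_d-p_0)|\geq\theta$ for distinct centres $p_0,\dots,p_d$.
\item[(ii)] If $\ell_1,\dots,\ell_k$ define folds and $k\leq n$, then $|d\ell_1\wedge\dots\wedge d\ell_k|$ is zero or at least $\theta$. If it is zero, then $|\ell_1\wedge\dots\wedge\ell_k|$ is zero or at least $\theta$.
\end{enumerate}
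In the last expression $\ell$ stands for $(d\ell,\ell(0))\in\R^n$; when the first wedge product vanishes, the second does not depend on the origin.

Indeed, the squares of these quantities are given by finitely many polynomials in a bounded number of centres, one for each pattern of repetitions. They are invariant under Euclidean isometries. For a nonzero polynomial, the set where its modulus is at most $s$ has measure $O(s^{1/C})$ in a fixed ball. So a quantity which is not identically zero, computed in the chart at the unmoved position of one of its centres, is less than $2\theta$ with probability at most $\eta^{-C}\theta^{1/C}$. Each of these events shares a centre with at most $\eta^{-C}$ others. The local lemma applies, and a change of chart has a negligible effect.

\step2 We define the height at which we shall truncate. Put $\e=\theta^5$. In a chart, consider the lists $T$ of $k$ folds with independent normals, $0\leq k\leq d$. Let $Y_T$ be the intersection of these folds, with $Y_\emptyset=\R^d$. For $y\in Y_T$, let $m(T,y)$ be the largest distance from $y$ to a centre used in $T$, with $m(\emptyset,y)=0$. For $|x|\leq50$ set
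\[
\mu(T,y)=\e^{\,n-k+n(m(T,y)-3)_+},\qquad
b(x)=\max_{T,\;y\in Y_T}\big(\mu(T,y)^2-|x-y|^2\big).
\]
Then $\e^{2n}\leq b\leq\e^2$. A maximizing pair has $m(T,y)<4$ and $|x-y|\leq\mu(T,y)\leq\e$. Hence $b$ is Lipschitz and, by (ii), independent of the chart up to a negligible error.

Let $(T,y)$ realize $b(x)$, and write $\mu=\mu(T,y)$. We claim that, if $H$ is a fold whose centres are within distance $2$ of $x$, then
\begin{equation}\label{eq-gap}
y\in H\qquad\text{or}\qquad\dist(y,H)>2\e^{-1/2}\mu .
\end{equation}
Suppose not, so that $0<\dist(y,H)\leq2\e^{1/2}$. If the normal of $H$ depended on those of $T$, the function defining $H$ would be a nonzero constant on $Y_T$. Its modulus would be at least $\theta/C$ by (ii), which is impossible. So $T'=(T,H)$ is one of our lists. By (ii) there is $y'\in Y_{T'}$ with
\[
|y-y'|\leq C\theta^{-1}\e^{-1/2}\mu\leq\e^{-3/4}\mu\leq\e^{1/4}.
\]
The centres of $H$ are within distance $3$ of $y'$. Therefore
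\[
\mu(T',y')\geq\e^{-1+n\e^{1/4}}\mu\geq\frac{\mu}{2\e}.
\]
This gives $\mu(T',y')^2-|x-y'|^2>\mu^2\geq b(x)$, a contradiction.

\step3 We construct the complex. Put $\delta=\e^{2n+2}$, and choose numbers $c_v\in[1-\delta,1]$ independently and uniformly. The labels are the pairs $s=(v,j)$, where $j$ is an integer with $0\leq j\leq\delta^{-1}-2$. Set $\varrho_s=c_v-j\delta$. In a chart, define
\[
f_v(x,t)=|x-p_v|^2+t,\qquad(x,t)\in\R^d\times\R,
\]
and call $\{f_v=\varrho_s\}$ the \emph{sphere} $s$. In the coordinates $(x,t+|x|^2)$ the spheres are affine hyperplanes. For $t>0$ we regard $(x,\sqrt t)$ as a point of the upper half-space model of $\HH^n$, and then the spheres are hyperbolic hyperplanes. The closures of the complementary regions are the \emph{cells}. The \emph{position} of a cell is the point of $\Z^{\mathcal V}$ whose $v$-th coordinate is the number of $j$ with $f_v<\varrho_{(v,j)}$ in its interior. We only consider cells near points with $|x|\leq50$ and $t\geq-1$, so centres outside the chart have coordinate zero.

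By (i), $n$ spheres with distinct centres meet transversally in one point, which we call a \emph{node}. For a suitable power $\theta'\leq\delta/2$ of $\eta$, we can arrange that each node $(x,t)$ with $t\geq-1/2$ satisfies
\begin{equation}\label{eq-margin}
|t-b(x)|\geq\theta',\qquad|f_v(x,t)-\varrho_s|\geq\theta'\quad\text{for every other sphere }s=(v,j).
\end{equation}
To see this, work in the chart at one of the $n$ centres, with $t\geq-1$ and $2\theta'$ in place of $\theta'$. Adding a common constant to the $n$ numbers $c_v$ defining the node fixes $x$ and translates $t$. Changing another $c_v$ does not move the node. So the probability of failure is at most $\eta^{-C}\theta'$. Each event shares a variable with at most $\eta^{-C}$ others, and the local lemma applies again.

Call a node \emph{high} if $t>b(x)$, and \emph{low} otherwise. The positions of the $2^n$ cells around a high node are the vertices of a unit $n$-cube in $\R^{\mathcal V}$. By \eqref{eq-margin}, the high nodes and their cubes do not depend on the chart. Let $K^+$ be the union of these cubes. There are at most $\lambda^d\eta^{-C}$ of them. An edge along which the $v$-th coordinate goes from $j$ to $j+1$ is oriented in that sense and labelled $(v,j)$. For $s=(v,j)$ and $s'=(v',j')$ put
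\[
G(s,s')=\tfrac12\big(\varrho_s+\varrho_{s'}-|p_v-p_{v'}|^2\big),
\]
using the ambient Euclidean distance. At a high node this is, up to a negligible error, the Gram matrix of the inner normals $(p_v-x,-\sqrt t)$ of the $n$ hemispheres. Its determinant is at least $\e^{2n}\theta^2/2$ by (i). Hence the eigenvalues of each $G_{I(c)}$ lie in $[\eta^C,n]$.

\step4 Let $D$ be a cell with nonzero position which contains a high node. We show that $D$ is a compact polytope in $\HH^n$ of diameter at most $C\eta$. It is then simple, by \eqref{eq-margin}.

We have $D\subset\{f_{v_0}\leq1\}$ for some $v_0$, and we work in the chart at $p_{v_0}$. Fix a large constant $C_1=C_1(n)$. Suppose that $D$ contains a point $(x,t)$ with $\e^{2n}\leq t\leq1-5C_1^2\eta^2$. Choose $n$ centres within $3\eta$ of the vertices of a regular simplex with barycentre $x$ and circumradius $C_1\eta$. Their functions $f_v$ take values in $[3\delta,1-\delta]$ at $(x,t)$, so each of them varies by at most $\delta$ on $D$. It follows that $x$ and $t$ vary by at most $C\delta/\eta\leq\e t$ on $D$, which proves the assertion. If there is no such point, then $t>1-5C_1^2\eta^2$ on the connected set $D$, and the assertion follows from $f_{v_0}\leq1$.

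\step5 Let an edge of $D$ join a low node $(x,t)$ to a high node $(x',t')$. We show that it points upwards, at an angle at most $C\eta$ with the vertical.

The edge lies on $d$ spheres, whose centres span a fold $H$. Let $\sigma$ denote signed distance to $H$. Along the edge, $x$ moves orthogonally to $H$ and $t+\sigma(x)^2$ is constant. Let $(T,y)$ realize $b$ at the low node, put $\mu=\mu(T,y)$, and choose the sign so that $\sigma(y)\geq0$. Along the edge,
\[
t+|x-y|^2=\text{const}-2\sigma(x)\sigma(y).
\]
The left side is at most $\mu^2$ at the low node, and exceeds $\mu^2$ at the high one. Hence $\sigma(y)>0$ and $\sigma(x')<\sigma(x)$. We have $|x-y|\leq\mu$, and Step 4 gives $|x-x'|\leq\sqrt t\leq\mu$. So \eqref{eq-gap} yields
\[
\sigma(x)>\sigma(x')>\e^{-1/2}\mu\geq\e^{-1/2}\sqrt t .
\]
The edge is therefore an ascending arc of a semicircle, which starts at an angle at most $\e^{1/2}$ with the vertical. Its hyperbolic length is at most $C\eta$, and the assertion follows.

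\step6 We determine the tangent cones. Let $D$ be as in Step 4. The cubes of $K^+$ containing its position correspond to the high vertices $z$ of $D$. Up to a negligible error, the tangent cone is the union of the outer normal cones of $D$ at these vertices, glued along their common faces.

View $\HH^n$ as the hyperboloid in $\R^{n,1}$ and fix $o\in D$. The normal cone at $z$ lies in $z^\perp$, and the orthogonal projection $z^\perp\to o^\perp$ is $(1+C\eta)$-bi-Lipschitz. The projected cones, over all vertices $z$, form the Euclidean normal fan of $D$ in the Klein model centred at $o$. So they tile $o^\perp\cong\R^n$. Let $\Theta$ be the union of those coming from high vertices. If all vertices are high, then $\Theta=\R^n$.

Otherwise, the frontier of $\Theta$ consists of the normal cones of the edges considered in Step 5. Each of these is orthogonal to its edge, and $\Theta$ lies on the side of the high end. Let $\nu$ be any direction pointing at least $C\eta$ above the horizontal. A generic line with direction $\nu$ can enter $\Theta$ but cannot leave it, so $\Theta+\R_+\nu\subset\Theta$. Thus $\Theta$ is the epigraph of a homogeneous, piecewise linear, $C\eta$-Lipschitz function. Subtracting this function from the vertical coordinate maps $\Theta$ onto a half-space, with distortion $1+C\eta$.

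Consider finally the position $0$. The boundary of its cell is the graph
\[
t=\max_v(c_v-|x-p_v|^2)\geq1-C\eta^2,
\]
so all its nodes are high. They are the vertices of the power diagram of the weighted centres. The dual simplices have diameter at most $C\eta$, and triangulate the central part of each chart. The link of $0$ has one simplex for each node, spanned by the vectors $(p_v-x,-\sqrt t)$. Send the direction of $\sum\beta_v(p_v-x,-\sqrt t)$, where $\beta_v\geq0$ and $\sum\beta_v=1$, to the point of $Q_\lambda$ nearest to $\sum\beta_vp_v$. In a chart, this is central projection onto the dual simplices, followed by a map with negligible Lipschitz distance from the identity; here we use (i). It is therefore a $(1+C\eta)$-bi-Lipschitz homeomorphism onto $Q_\lambda$.

We have shown that $K^+\setminus\{0\}$ is a manifold with boundary. Let $K$ be the double of $K^+$ along this boundary, and let the poles be the two copies of $0$. All the other vertices are almost flat. The same holds for the remaining points, since a cube of positive dimension has a vertex which is not a pole. To conclude, multiply $G$ by a large power of $1/\eta$ and round its values to integers.
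\end{proof}

For the next lemma we need hyperbolic manifolds with corners, one for each parallelepiped, whose faces match exactly. We obtain them as moduli spaces of lattices. The passage to unimodular lattices is in the spirit of Nikulin's gluing \cite{Nik}.

\begin{proof}[Proof of Lemma \ref{lem-hyp}]
Put $R_k=10^k(R+\log\kappa)$, and let $q$ be the least integer larger than $e^{20R_n}$. Let $\OO=\Z[\sqrt2]\subset\R$, with Galois conjugation $\alpha\mapsto\alpha^\sigma$. Recall that $|\alpha\alpha^\sigma|\geq1$ for nonzero $\alpha\in\OO$.

\step1 Let $I$ be the label set of a cube. An \emph{$I$-lattice} is a free $\OO$-module $U$ of rank $2|I|+1$, with a unimodular symmetric bilinear form, an orientation of $U\otimes_\OO\R$, and vectors $\xi_i\in U$ for $i\in I$, such that:
\begin{itemize}
\item $\la\xi_i,\xi_j\ra=-qG_{ij}$, and the $\xi_i$ are linearly independent modulo every prime ideal dividing $q$;
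\item their orthogonal complement $E\subset U\otimes_\OO\R$ has signature $(|I|,1)$, and the complement $E^\sigma$ for the conjugate embedding is positive definite.
\end{itemize}
In particular $U\cap E$ contains no nonzero isotropic vector. Let $\HH(U)$ be the two-sheeted hyperboloid $\{z\in E:\la z,z\ra=-1\}$. Define
\[
Z_I=\bigsqcup_U\HH(U)/\operatorname{Aut}(U),
\]
where $U$ runs over the isomorphism classes of $I$-lattices. The negative units of $\OO$ with positive conjugate form one square class. Hence there is exactly one $\emptyset$-lattice, it has no nontrivial automorphism, and $Z_\emptyset$ consists of two points.

We claim that $Z_I$ is a hyperbolic manifold with injectivity radius at least $\frac12\log q$. Let $1\neq\gamma\in\operatorname{Aut}(U)$. Modulo $q$, the $\xi_i$ span an isotropic summand $W$. The map $\gamma$ is the identity on $W$, hence on its dual $(U/qU)/W^\perp$. Since $\det\gamma=1$, it is also the identity on the rank one module $W^\perp/W$. So $\alpha=\tr\gamma-2|I|-1$ belongs to $q\OO$. On $E^\sigma$ the map $\gamma$ is orthogonal and nontrivial, so $0<|\alpha^\sigma|\leq2n+2$. It follows that $|\alpha|\geq q^2/(2n+2)$. On the other hand, if $\gamma$ moves a point of $\HH(U)$ by a distance $l$ within its sheet, then $|\alpha|\leq(2n+2)e^l$. Thus $l\geq\log q$, as claimed.

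\step2 We show that $Z_I$ is compact, with volume at most $q^{C(n)}$. Given $(U,z)$, embed $U$ as a $\Z$-lattice in the sum of its two real forms. Make this sum Euclidean by reversing the sign of the form on $z$ and on both spans of the $\xi_i$. By unimodularity, the covolume depends only on $|I|$. A nonzero $u\in U$ has a nonzero product with some $\xi_i$ or with itself, so its length is at least $(q\kappa)^{-1/2}$. By Minkowski's second theorem, $U$ has a $\Z$-basis $(u_a)$ with lengths at most $q^{C(n)}$.

There are at most $q^{C(n)}$ possibilities for the list of products $\la u_a,u_b\ra$, $\la u_a,\xi_i\ra\in\OO$. This list determines the $I$-lattice with its basis, up to orientation. If the same basis is short for $z$ and $z'$, then the two Euclidean norms agree up to a factor $q^{C(n)}$, whence $|\la z,z'\ra|\leq q^{C(n)}$. So $Z_I$ is covered by $q^{C(n)}$ closed balls of radius $C(n)\log q$. This proves the assertion.

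\step3 A \emph{wall vector of type $i$} is a vector $w\in U$ with
\[
\la w,w\ra=0,\qquad\la w,\xi_j\ra=\delta_{ij}\quad(j\in I).
\]
Its \emph{wall} is $\HH(U)\cap w^\perp$. Put $\Gamma=(qG_I)^{-1}$. The projection of $w$ to $E$ is $\bar w=w+\sum_j\Gamma_{ij}\xi_j$. For wall vectors of types $i$ and $j$,
\begin{equation}\label{eq-walls}
\la\bar w,\bar w'\ra=\la w,w'\ra+\Gamma_{ij}.
\end{equation}
In particular, walls are hyperplanes. The entries of $\Gamma$ have modulus at most $1/q$, so the Cauchy--Schwarz inequality in $E^\sigma$ gives $|\la w,w'\ra^\sigma|\leq2/q$. If $\la w,w'\ra\neq0$, then $|\la w,w'\ra|\geq q/2$. By \eqref{eq-walls}, the hyperbolic cosine of the distance between the walls is then at least $q^2/2-1$. We conclude that
\begin{equation}\label{eq-sep}
\text{walls at distance less than $\log q$ satisfy }\la w,w'\ra=0 .
\end{equation}
If two such walls have the same type, then $w-w'\in U\cap E$ is isotropic, so $w=w'$.

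For $J\subset I$, a \emph{$J$-frame} is a family of mutually orthogonal wall vectors $w_j$, one of each type $j\in J$. The vectors $\xi_j,w_j$, $j\in J$, span a unimodular sublattice, oriented by the pairs $(\xi_j,w_j)$. Its orthogonal complement $U'$, with the vectors
\begin{equation}\label{eq-restrict}
\xi_k'=\xi_k+q\sum_{j\in J}G_{kj}w_j\qquad(k\in I\setminus J),
\end{equation}
is an $(I\setminus J)$-lattice. The hyperboloid $\HH(U')$ is the intersection of the walls of the frame. The wall vectors of $U'$ are exactly those of $U$ which have type in $I\setminus J$ and are orthogonal to the frame.

This construction is reversible. The Gram matrix of the $\xi_j,w_j$ is prescribed, so we can add their span orthogonally to any $(I\setminus J)$-lattice and recover $\xi_k$ from \eqref{eq-restrict}. Thus $I$-lattices with a $J$-frame are the same as $(I\setminus J)$-lattices, isomorphisms included. Removing two disjoint sets of labels successively amounts to removing their union. Together with \eqref{eq-sep}, this shows that the points of $Z_I$ lying on walls of all the types in $J$ form a canonical copy of $Z_{I\setminus J}$. The remaining walls cut out on it exactly its own walls.

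\step4 For a cube $c$, let $P_c$ be $Z_{I(c)}$ cut open along all the walls. For a wall of type $i$, assign the side $\la z,w\ra\geq0$ to the initial facet of $c$ in the direction $i$, and the other side to the terminal facet. By Step 3, each face $c'\subset c$ gives an embedding $P_{c'}\subset P_c$ as a totally geodesic face, and these embeddings are compatible. Glue the $P_c$ accordingly to get $\mathcal H$. The stratum of $c$ is the complement of the walls in $Z_{I(c)}$. Step 2 gives (c).

The inner normals of the initial facets of a parallelepiped form the basis dual to its edges. Their Gram matrix is $G_I^{-1}$. By \eqref{eq-walls}, $P_c$ therefore has the same angles as $c$, and the tangent cones of $\mathcal H$ are those of $K$.

Let $z$ be in the stratum of $c'$, represented in $\HH(U')$, and let $\rho<\frac12\log q$. Assume that $z$ is at distance at least $\rho+\log\kappa$ from the walls of $U'$. For $c\supset c'$, let $U$ be the corresponding lattice with its frame. By \eqref{eq-sep}, a wall of $U$ meeting $B(z,\rho)$ belongs to the frame or is a wall of $U'$. The hyperbolic sine of the distance to a wall of type $k$ is $|\la z,w\ra|/\sqrt{\Gamma_{kk}}$, and the values of $\Gamma_{kk}$ for $U$ and $U'$ differ by a factor at most $\kappa$. So the second case does not occur. By Step 1, the $\rho$-ball about $z$ in each $P_c$ is then an embedded sector. These sectors fit together as in the hyperbolic cone, and $B(z,\rho/2)$ is conical. In particular (b) holds.

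Finally, let $\zeta\in\mathcal H$. Let $k\leq n$ be the largest integer such that a stratum of codimension at least $k$ has a point $z$ within distance $R_k$ of $\zeta$. Then $z$ is at distance at least $9R_k$ from the strata of larger codimension. Taking $\rho=8R_k$ above, we see that $B(z,4R_k)$ is conical. It contains $B(\zeta,R)$, which proves (a).
\end{proof}

The last lemma is proved by mollifying charts, as in \cite{Shi}.

\begin{proof}[Proof of Lemma \ref{lem-smooth}]
We use the following standard fact; compare \cite{Joh}. Let $f$ be a locally $(1+C\eta)$-bi-Lipschitz map from a hyperbolic ball of radius $10\sigma\leq10$ to $\HH^n$. Then, on the concentric ball of radius $3\sigma$, $f$ is $(1+C\eta)$-bi-Lipschitz and within $C\eta\sigma$ of an isometry. The first assertion follows by lifting geodesics. The second follows by recovering points from their distances to the vertices of a regular simplex. Applied to an exponential map followed by one of the given charts, this fact also yields the injectivity radius bound, at every stage of the construction.

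Choose a maximal $1$-separated subset of $Y\setminus A$, and divide it into a bounded number of $20$-separated classes. Let $A_j$ be the union of $A$ and the closed unit balls centred in the first $j$ classes. We construct inductively a smooth structure and a metric $g_j$, with the required bi-Lipschitz and curvature bounds, on the $5^{-j}$-neighbourhood of $A_j$. For $j=0$ they are given.

Put $\tau=5^{-j}$, and write $W(s)$ for the $s$-neighbourhood of $A_j$. Let $y$ be in the next class, with chart $f:B(y,10)\to\HH^n\subset\R^{n,1}$. Choose a smooth function $0\leq\sigma\leq\tau/100$, supported in $W(\tau/2)\cap B(y,4)$, with $|\nabla\sigma|\leq1/100$ and bounded higher derivatives. We take it equal to a constant at least $1/C$ on $W(\tau/3)\cap B(y,3)$. Let $\psi$ be a radial mollifier supported in the unit ball. Define $\tilde f(x)$ to be the radial projection to $\HH^n$ of
\[
\int_{T_xW(\tau)}f\big(\exp_x(\sigma(x)v)\big)\,\psi(v)\,dv ,
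\]
and put $\tilde f=f$ where $\sigma=0$.

Let $\sigma(x)>0$, and rescale source and target by $1/\sigma(x)$. On $B(x,\sigma(x))$ the average is then an integral operator whose kernel has bounded derivatives. If $g_j$ were hyperbolic, the construction would reproduce isometries exactly. In normal coordinates, $g_j$ is $O(\eta)$-close to the hyperbolic metric with all derivatives, and $f$ is uniformly $O(\eta)$-close to an isometry. Hence, on the rescaled ball, $\tilde f$ is $O(\eta)$-close to that isometry with all derivatives.

This gives the $(1+C\eta)$-bi-Lipschitz inequality for $\tilde f$ at pairs with $d(x,x')\leq\frac12\max(\sigma(x),\sigma(x'))$. For the other pairs it follows from $d(\tilde f,f)\leq C\eta\sigma$. By invariance of domain, $\tilde f$ is a chart on $B(y,3)$. It is smoothly compatible with $W(\tau/3)$, and on the overlap $\tilde f^*g_{\HH^n}-g_j$ is $O(\eta)$ with all derivatives. On $B(y,3)$ set
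\[
g_{j+1}=\chi g_j+(1-\chi)\tilde f^*g_{\HH^n},
\]
where the cutoff $\chi$ equals $1$ on $W(\tau/5)$ and is supported in $W(\tau/4)$. Doing this for all the points of the class completes the inductive step. After a bounded number of steps, $A_j=Y$.
\end{proof}

\section{The Einstein deformation}

We now perturb $g_\eta$ to an Einstein metric. For every metric we write $L=\Delta_L+2(n-1)$, which is a self-adjoint operator.

\subsection{Preliminaries on the linearized equation}

For a hyperbolic metric,
\[
Lu=\nabla^*\nabla u-2u+2(\tr u)g .
\]
The Weitzenb\"ock formula used by Koiso, see \cite[Section 12.H]{Bes}, gives $\int|\nabla u|^2\geq\int\big(n|u|^2-(\tr u)^2\big)$ for compactly supported $u$. For an arbitrary metric both formulas acquire only zero order terms in $\Rm-\Rm_{-1}$. Since $n\geq3$, we get
\begin{equation}\label{eq-koiso}
\int\la Lu,u\ra\geq\int\big(1-C|\Rm-\Rm_{-1}|\big)|u|^2 .
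\end{equation}
On $L^\infty$ there is no such gap, but the following estimate holds. The heat kernel bound behind it is due to Bamler \cite{Bam2}. We include a short proof.

\begin{lemma}\label{lem-heat}
There is $C_0=C_0(n)\geq1$ such that, on $\HH^n$,
\[
\tau\|u\|_\infty\leq C_0\|(L+\tau)u\|_\infty
\]
for every $\tau>0$ and every bounded symmetric $2$-tensor $u$ with $Lu$ bounded.
\end{lemma}

\begin{proof}
It suffices to bound $e^{-tL}$ on $L^\infty$, uniformly in $t$. Indeed, uniqueness of bounded solutions of the heat equation gives
\[
u=e^{-T(L+\tau)}u+\int_0^Te^{-t(L+\tau)}(L+\tau)u\,dt,
\]
and we let $T\to\infty$. On multiples of the metric, the bound follows from the maximum principle.

Let $k_t$ be the heat kernel on trace-free tensors with pole $o$, and let $r=d(o,\cdot)$. Its Hilbert--Schmidt norm $m=|k_t|$ is radial. By Kato's inequality it is at most $Ce^{2t}$ times the scalar heat kernel, which justifies the integrations below. We must bound $\|m\|_1$ for $t\geq1$.

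Use a parallel orthonormal frame $\partial_r,e_1,\dots,e_{n-1}$ along a ray. Let $A_j$ be the infinitesimal rotation in the plane of $\partial_r$ and $e_j$, acting on tensors. The invariance of $k_t$ under rotations about $o$ gives
\[
\nabla_{e_j}k_t=\coth r\,A_jk_t-(\sinh r)^{-1}k_tA_j .
\]
The operator $-\sum A_j^2$ is the difference of the Casimir operators of $\mathfrak{so}(n)$ and $\mathfrak{so}(n-1)$. Its eigenvalues on the tangential, mixed and radial trace-free tensors are $2$, $n+2$ and $2n$. Hence $|\nabla k_t|^2\geq|\nabla m|^2+(2-Ce^{-r})m^2$, and weakly
\[
\partial_tm\leq\operatorname{div}\nabla m+Ce^{-r}m .
\]
Now $e^{-r}\in L^n(\HH^n)$, and $\|m\|_2\leq Ce^{-t}$ for $t\geq1$ by \eqref{eq-koiso}. H\"older's inequality gives
\[
\frac d{dt}\|m\|_1\leq C\|m\|_{n/(n-1)}\leq Ce^{-2t/n}\|m\|_1^{1-2/n}.
\]
Therefore $\|m\|_1$ stays bounded.
\end{proof}

\subsection{The proof of Theorem \ref{thm-einstein}}

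Let $X$ be a nondegenerate Poincar\'e--Einstein manifold, and let $(N_\eta,g_\eta)$ be given by Theorem \ref{thm-closing}. These manifolds have uniformly bounded geometry, so the Sobolev and elliptic constants do not depend on $\eta$.

\begin{lemmaA}\label{lem-inverse}
For every $p\in(n,\infty)$ there is $C_p$ such that, for all sufficiently small $\eta$, the operator $L:W^{2,p}(N_\eta)\to L^p(N_\eta)$ is invertible and $\|L^{-1}\|\leq C_p$.
\end{lemmaA}

\begin{proof}
Fix a point of $X$, and let $d_0$ be the distance in $N_\eta$ to its four copies. Let $\chi$ be a cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $V=B\chi(d_0/R)$. We fix $B$ so large that the zero order part of $L+B$ is nonnegative and that, by \eqref{eq-koiso},
\begin{equation}\label{eq-L2}
L+V\geq\tfrac12\quad\text{on }L^2(N_\eta)
\end{equation}
for all large $R$ and small $\eta$. We also fix $\tau>0$ with $4C_0(2\tau)^{2/p}\leq\frac12$.

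\step1 We claim that, for some large $R$ and all small $\eta$,
\begin{equation}\label{eq-Linfty}
\tau\|u\|_\infty\leq2C_0\|(L+V+\tau)u\|_\infty .
\end{equation}
Otherwise there are $R_i\to\infty$, $\eta_i\to0$, tensors $u_i$ and points $x_i$ with
\[
\|u_i\|_\infty=|u_i(x_i)|=1,\qquad\|(L+V+\tau)u_i\|_\infty<\frac{\tau}{2C_0}.
\]
Since the resolvent is an integral operator, we may take $(L+V+\tau)u_i$ smooth, so that $u_i\in C^2$. The maximum principle excludes $V(x_i)=B$. Hence $d_0(x_i)\to\infty$, and the metrics pulled back by $\exp_{x_i}$ converge smoothly to that of $\HH^n$. Along a subsequence, $V$ converges to a constant $V_\infty\geq0$, and $u_i$ converges in $C^1_{\rm loc}$ to a tensor $u$ with
\[
\|u\|_\infty=1,\qquad\|(L+V_\infty+\tau)u\|_\infty\leq\frac{\tau}{2C_0}.
\]
This contradicts Lemma \ref{lem-heat}. From now on $R$ is fixed.

\step2 By \eqref{eq-L2} and \eqref{eq-Linfty}, the complexification of $\tau(L+V+\tau)^{-1}$ has norm at most $2\tau$ on $L^2$, and at most $4C_0$ on $L^\infty$. By the Riesz--Thorin theorem and the choice of $\tau$, its norm on $L^p$ is at most $\frac12$. A Neumann series gives
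\begin{equation}\label{eq-Lp}
\|(L+V)^{-1}\|_{L^p\to L^p}\leq\tau^{-1}.
\end{equation}

\step3 We remove the potential. Suppose that $\eta_i\to0$, $\|u_i\|_p=1$ and $\|Lu_i\|_p\to0$. Put $w_i=(L+V)^{-1}(Vu_i)$. By \eqref{eq-Lp}, $\|u_i-w_i\|_p\to0$, and $\|Vu_i\|_p$ is bounded away from zero. The support of $V$ lies in four copies of a fixed compact subset of $X$. So $Vu_i$ is bounded in $L^2$, and the same holds for $w_i$ by \eqref{eq-L2}.

By interior estimates, a subsequence of $u_i$ converges locally, on each of the four copies, to a solution of $Lu=0$ on $X$. One of these limits is nonzero. It is also a local limit of the $w_i$, so it belongs to $L^2(X)$. This contradicts nondegeneracy.

Thus $\|u\|_p\leq C_p\|Lu\|_p$ for small $\eta$. The elliptic estimate gives the bound in $W^{2,p}$, and surjectivity follows from self-adjointness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-einstein}]
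We use the Bianchi gauge, as in \cite{Biq,And}. Let $\beta=\delta_{g_\eta}+\frac12d\tr_{g_\eta}$, and for $g=g_\eta+u$ put
\[
\Phi(u)=\ric_g+(n-1)g+\delta_g^*\beta u=\Phi(0)+\tfrac12Lu+\mathcal Q(u).
\]
The error $\Phi(0)$ vanishes on the four copies, and is $O(\eta)$ with all derivatives elsewhere. Since $\vol N_\eta\leq\eta^{-C}$, we can fix $p>n$ so large that
\[
\|\Phi(0)\|_p\leq C\eta^{1-C/p}\leq\eta^{1/2}.
\]
The remainder $\mathcal Q$ is at least quadratic in $(u,\nabla u,\nabla^2u)$, and affine in $\nabla^2u$. As $W^{2,p}$ embeds uniformly in $C^{1,1-n/p}$, for small $u,u'$ we have
\[
\|\mathcal Q(u)-\mathcal Q(u')\|_p\leq C\big(\|u\|_{W^{2,p}}+\|u'\|_{W^{2,p}}\big)\|u-u'\|_{W^{2,p}} .
\]
By Lemma \ref{lem-inverse}, the map $u\mapsto-2L^{-1}(\Phi(0)+\mathcal Q(u))$ is a contraction of the ball of radius $4C_p\eta^{1/2}$ in $W^{2,p}$. Its fixed point solves the quasilinear elliptic system $\Phi(u)=0$. By Schauder estimates, $u$ is smooth and $\|u\|_{C^k}\leq C_k\eta^{1/2}$ for every $k$.

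In particular $\ric_g<0$. Applying the Bianchi operator of $g$ to $\Phi(u)=0$, we get $(\nabla^*\nabla-\ric_g)\beta u=0$. Integration by parts gives $\beta u=0$, and so $\ric_g=-(n-1)g$. It remains to take $\eta$ small, $M=\{r\leq r_\eta\}$, and for $N$ a component of $N_\eta$ containing a copy of $M$.
\end{proof}

\section{Some applications}

Theorem \ref{thm-closing} reduces the search for a closed extension to the construction of a funnel. We use this twice, and then return to Einstein metrics.

\subsection{Closed extensions with negative curvature}

The funnel is obtained by warping, as in \cite{PV2,GB}. Let $M$ be compact and connected, with strictly convex boundary. Extend its metric to $[0,\infty)\times\partial M$ in the form $g'=dt^2+h_t$, with $h_t$ constant for $t\geq1$.

\begin{lemma}\label{lem-funnel}
For all small $t_1>0$ and all large $k$, there is a metric $\hat g$ on $X=M\cup([0,\infty)\times\partial M)$ which extends $g_M$ and satisfies:
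\begin{enumerate}
\item[(a)] $k^2\hat g$ is asymptotically hyperbolic;
\item[(b)] on $\{0\leq t\leq t_1\}$, $\sect_{\hat g}$ is at most the maximum of $\sect_{g'}$ on this set, and $\sect_{\hat g}\leq-k^2/2$ for $t\geq t_1$;
\item[(c)] the principal curvatures of the slices are bounded below by a positive constant independent of $t_1$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be smooth and nondecreasing, equal to $0$ for $t\leq0$ and to $k$ for $t\geq t_1$. Put $\varphi=\exp\int_0^t\omega$ and $\hat g=dt^2+\varphi^2h_t$. If $\mathcal S$ is the shape operator of the slices for $g'$, the new one is $\mathcal S+\omega$. Since $\mathcal S\geq s_0>0$ for small $t$, (a) and (c) hold.

Every plane has an orthonormal basis $\cos\alpha\,e_1+\sin\alpha\,\partial_t$, $e_2$, with $e_1,e_2$ orthonormal and tangent to a slice. By the Gauss, Codazzi and Riccati equations, its curvature is
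\begin{align*}
&\cos^2\!\alpha\,\big(\varphi^{-2}F_1-\det(\mathcal S+\omega)|_{e_1\wedge e_2}\big)+\sin\alpha\cos\alpha\,\varphi^{-1}F_2\\
&\qquad+\sin^2\!\alpha\,\big(F_3-2\omega\la\mathcal Se_2,e_2\ra-\omega'-\omega^2\big),
\end{align*}
where the bounded terms $F_i$ depend only on $g'$ and on the directions of $e_1,e_2$. For $t\leq t_1$ this exceeds a sectional curvature of $g'$ by at most
\[
C\log\varphi-2s_0\omega\leq(Ct_1-2s_0)\omega\leq0 .
\]
For $t\geq t_1$ it is at most $C(1+k)-k^2$. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-closed}]
We may assume that $M$ is connected. Enlarge it by a thin collar on which $\sect<\Lambda$. By the Riccati equation, the nearby outer parallel hypersurfaces are strictly convex, so we may also assume that $\partial M$ is strictly convex. For $t_1$ small and $k$ large, Lemma \ref{lem-funnel} gives $\sect_{\hat g}<\Lambda$. Apply Theorem \ref{thm-closing} to $k^2\hat g$. For small $\eta$, $(N_\eta,k^{-2}g_\eta)$ is the required extension.
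\end{proof}

\subsection{Anosov extensions}

The next result answers \cite[Problem A]{GB} for strictly convex boundaries, with no restriction on their topology.

\begin{corollary}\label{cor-anosov}
A compact connected manifold $M$ with strictly convex boundary has a closed Riemannian extension with Anosov geodesic flow if and only if the following condition holds.
\begin{enumerate}
\item[$(*)$] Along every geodesic segment, ray or line of $M$, a bounded normal Jacobi field which vanishes at the finite endpoints is zero.
\end{enumerate}
\end{corollary}

Here rays and lines are not required to minimize. For segments, $(*)$ is the absence of conjugate points. For lines, it follows from hyperbolicity of the trapped set. For rays, it is the transversality of the stable and vertical bundles, for which see \cite[Section 2.2]{Gui}.

\begin{proof}
The condition holds in every closed manifold with Anosov geodesic flow, by \cite{Kli,Ebe}. Conversely, assume $(*)$.

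We first claim that, for $t_1$ small and $k$ large, no complete geodesic of $(X,\hat g)$ carries a nonzero bounded normal Jacobi field. Otherwise, take such fields $J$ along a sequence with $t_1\to0$ and $k\to\infty$, normalized by $\sup|J|=1$ and $|J(0)|\geq\frac12$. By Lemma \ref{lem-funnel}(b), $|J|''\geq-C$, so the functions $|J|$ are uniformly Lipschitz. By (c), the geodesic lies in $M$ during an interval $I$, spends a time $o(1)$ in $\{0<t<t_1\}$, and otherwise runs along half-lines in $\{t\geq t_1\}$. On these half-lines $|J|''\geq\frac12k^2|J|$. Boundedness forces $|J|'\leq-k|J|/\sqrt2$ in the outgoing direction, so $|J|\leq C/k$ there. Hence $|J|\to0$ uniformly outside $I$, and $I$ contains a fixed neighbourhood of $0$. A subsequential limit violates $(*)$, which proves the claim.

Fix such a metric and apply Theorem \ref{thm-closing} to $k^2\hat g$. For small $\eta$, $N_\eta$ has no nonzero bounded normal Jacobi field either. Indeed, with the same normalization, a subsequence would converge to such a field on $X$, or to a nonzero bounded solution of $J''=J$ on $\R$.

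Finally, a linear flow on a vector bundle over a compact chain recurrent flow is hyperbolic if it has no nonzero bounded orbit \cite{SS,Sel}. The geodesic flow of $N_\eta$ preserves a volume, so it is chain recurrent. It is therefore Anosov.
\end{proof}

\subsection{Limits of closed negatively curved Einstein manifolds}

We conclude with the case in which nondegeneracy is automatic.

\begin{corollary}\label{cor-brooks}
Every negatively curved Poincar\'e--Einstein manifold $X$ is a smooth pointed limit of closed negatively curved Einstein manifolds $N_i$ such that $\pi_1(X)$ injects in $\pi_1(N_i)$. If $X$ is a convex cocompact hyperbolic manifold, the sectional curvatures of $N_i$ converge uniformly to $-1$.
\end{corollary}

\begin{proof}
By \cite[Theorem A]{Lee}, $X$ is nondegenerate. Its curvature is bounded away from zero, so Theorem \ref{thm-einstein} gives the $N_i$ and the assertions on their curvature. For $r_0$ large, the domain $\{r\leq r_0\}$ is a strictly convex deformation retract of $X$. It remains strictly convex in $N_i$. A nontrivial element of its fundamental group is thus represented by a geodesic loop of $N_i$, which is not contractible by the Cartan--Hadamard theorem.
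\end{proof}

For $n=3$ Einstein metrics have constant curvature, and we recover the approximation theorem of Brooks. For $n\geq4$, Graham and Lee \cite{GL} fill every conformal class near the round one on $\mathbb S^{n-1}$ by a negatively curved Einstein metric on the ball. Thus, although each closed negatively curved Einstein manifold is rigid, their limits contain an infinite dimensional family.

\begin{remark}\label{rem-exact}
\rm The embedding in Theorem \ref{thm-einstein} cannot be taken isometric in general. Let $X$ be a Graham--Lee manifold which is not hyperbolic. Einstein metrics are analytic and $X$ is simply connected, so a complete Einstein extension of any domain of $X$ is covered by $X$. The Weyl tensor of $X$ is nonzero and tends to zero at infinity. Hence $X$ has no compact quotient.
\end{remark}

\end{document}
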